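\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\begin{document}
\title[Gaseous phases of periodic dimer models]{Uniqueness and local statistics for the gaseous phases of periodic dimer models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
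We study the dimer model on a doubly periodic, weighted, bipartite planar graph. Its ergodic Gibbs measures are indexed by a slope. At finitely many slopes they may be \emph{gaseous}, and these slopes produce facets in the limit shapes.

The prediction of Cohn, Kenyon and Propp, extended to periodic weights, says that near a point of a large domain the dimers follow the ergodic measure whose slope is the gradient of the limit shape. At gaseous points this has been verified for exactly solvable families of domains.

We prove the prediction at every gaseous point, including those on the edge of a facet, for general periodic weights and arbitrary domains. We also prove that a Gibbs measure whose height function stays sublinearly close to a plane of gaseous slope is the gaseous measure itself. No translation invariance is assumed. The argument compares independent samples, as does the reverse coupling that Caputo and Ganguly used for area-tilted line ensembles.
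\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article identifies the local statistics of a random dimer cover inside the gaseous facets of its limit shape, under arbitrary boundary conditions. We first recall how the question arises and what is known about it.

A dimer cover of a bipartite planar graph is encoded by a height function, so a random cover is a random surface. Domino and lozenge tilings are the classical examples. On a large domain the rescaled surface concentrates around a limit shape, which minimizes a surface tension functional; see \cite{CKP} for dominoes and \cite{Kuc} for periodic weights. On the whole plane there is exactly one ergodic Gibbs measure for each non-extremal slope \cite{She}. Kenyon, Okounkov and Sheffield \cite{KOS} computed these measures and showed that each is either liquid, with polynomially decaying correlations, or gaseous, with exponentially decaying ones.

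The two descriptions are linked by \cite[Conjecture 13.5]{CKP}: near a given point, the dimers should follow the ergodic measure whose slope is the gradient of the limit shape at that point. The same is expected for all periodic weights and in both phases; see for instance the discussions in \cite{CJ,BB}. Aggarwal \cite{Agg} proved the prediction in the liquid region of uniform lozenge tilings of general domains. Earlier, Laslier \cite{Las} had shown that local limits of that model are stable under bounded changes of the boundary heights. Uniform lozenge tilings, however, have no gaseous phase.

\medskip
\noindent\textbf{Facets and steps.}
The gaseous phase has been analysed through explicit formulas for the inverse Kasteleyn matrix. This was done for the two-periodic Aztec diamond in \cite{CJ,DK} and for Aztec diamonds with general periods in \cite{BB}; see \cite{BBG} for further solvable domains. We know of no result for general domains.

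Exponential decay of correlations does not settle the matter. The limit shape of a domain of size $R$ is blind to changes of size $o(R)$ in the boundary heights. Such changes can force $o(R)$ long \emph{steps} across a facet, and each step alters the statistics around it by a quantity of order one. At the edge of a facet steps are present even in the solvable case, where they form an Airy line ensemble \cite{BCJ,CDF}. One has to show that the steps neither gather near a given point nor stay pinned there. The second issue resembles the absence of interface states in the planar Ising model \cite{Aiz,Hig}, but here the number of interfaces is unbounded. The first is complicated by the cusp of the surface tension at a gaseous slope, where the limit shape equation is not uniformly elliptic.

For every gaseous slope we establish the following.
\begin{itemize}
\item Convergence of the local statistics to the gaseous measure in arbitrary domains.
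\item Uniqueness of that measure among all Gibbs measures with the same asymptotic slope.
\item A local law, which bounds the tilt of the surface at every scale above a constant.
\end{itemize}
The precise statements are in Section \ref{sec:main}, after the necessary background.

\section{Setup and known facts}\label{sec:setup}

Write $D(z,r)$ for the closed disc with centre $z$ and radius $r$, and $D_r=D(0,r)$. Write $v^\perp$ for the counterclockwise rotation of $v\in\R^2$ by a right angle.

\subsection{Dimer covers}
Let $\cG$ be a connected, simple, bipartite graph embedded in the plane, with polygonal edges and bounded faces. We assume that $\cG$ and its black and white colouring are invariant under $\Z^2$, with finitely many vertices per period. We also make the usual non-degeneracy assumption that each edge belongs to some dimer cover (perfect matching) of $\cG$. Fix periodic edge weights $\nu>0$, and let $\nu(M)$ be the product of the weights in a finite matching $M$. The letters $w$ and $b$ denote white and black vertices. The position of an edge is that of its white endpoint.

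A \emph{domain} is a finite set $\La$ of vertices that has a dimer cover, and such that every cycle in $\La$ encloses an even number of vertices outside $\La$. The dimer measure $\Pp_\La$ gives each cover of $\La$ a probability proportional to $\nu(M)$. We say that $\La$ \emph{contains} a planar set $U$ if it includes all vertices of the faces that meet $U$.

A random matching is \emph{Gibbs in $U$} if it covers these vertices and has the following property for every finite set $V$ of them: given the dimers not contained in $V$, the remaining ones have a law proportional to $\nu$. A \emph{Gibbs measure} is the law of a cover that is Gibbs in $\R^2$.

Simply connected regions that have a cover are domains. So is the set left free when a cover of $\cG$ is conditioned outside a finite set, because a conditioned dimer cannot cross a cycle of free vertices.

\subsection{Heights and lines}
Fix a $\Z^2$-periodic cover $M_0$. Orient an edge $e$ from white to black, and let $f_l,f_r$ be the faces to its left and right. The \emph{height function} of $M$ is defined, up to an additive constant, by
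\[
h_M(f_l)-h_M(f_r)=\ind_{e\in M}-\ind_{e\in M_0}.
\]
It is well defined on any disc whose vertices are covered. The maximum and minimum of two integer-valued height functions are again height functions. We view $h_M$ as a function on the plane, giving each point of the graph the value of an incident face. Then $|h_M(x)-h_M(y)|\le C(1+|x-y|)$.

For two matchings $M,M'$, orient the edges of $M\setminus M'$ from white to black and those of $M'\setminus M$ from black to white. These edges form disjoint directed paths and cycles, which we call the \emph{lines of $(M,M')$}. They are the level lines of $h_M-h_{M'}$, which is larger by one on their left. We shall often use the following observation.
\begin{equation}\label{eq:share}
\text{If a line of $(M,M')$ meets a line of $(M,M'')$, then they share an edge of $M$ there.}
\end{equation}
Indeed they share a vertex, and both contain the $M$-dimer at that vertex.

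\subsection{Kasteleyn matrices}
Let $K(w,b)=\pm\nu(wb)$ be a periodic Kasteleyn matrix of $\cG$, and $K_\La$ its restriction to a domain. By the parity condition in the definition of a domain, $|\det K_\La|$ is the partition function. Moreover \cite{Ken},
\begin{equation}\label{eq:det}
\Pp_\La(w_1b_1,\dots,w_kb_k\in M)=\prod_{i=1}^k K(w_i,b_i)\,\det\big[K_\La^{-1}(b_i,w_j)\big]_{i,j=1}^k .
\end{equation}
For $w,b$ in a fundamental domain and $z\in(\mathbb C^*)^2$, put $\widehat K_{wb}(z)=\sum_{x\in\Z^2}K(w,b+x)z^x$, and let $P(z)=\det\widehat K(z)$. The \emph{amoeba} is the image of $\{P=0\}$ under the map $z\mapsto\log|z|=(\log|z_1|,\log|z_2|)$.

\subsection{The ergodic measures}
A translation invariant measure has \emph{slope} $p$ if $\E[h(x+t)-h(x)]=p\cdot t$ for $t\in\Z^2$. The Newton polygon $N$ is the convex hull of the slopes of the $\Z^2$-periodic covers. We write $\sigma$ for the surface tension on $N$.

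For $B\in\R^2$ put $\nu_B(wb)=\nu(wb)e^{B\cdot(b-w)}$. On the torus $\cG/n\Z^2$, passing from $\nu$ to $\nu_B$ multiplies the weight of a cover of slope $p$ by a constant times $\exp(n^2B^\perp\cdot p)$. Thus $B^\perp$ is the variable dual to the slope.

A slope $s$ in the interior of $N$ is \emph{gaseous} if the compact convex set
\[
\cO=\{B:\ B^\perp\in\partial\sigma(s)\}
\]
has nonempty interior. We use the following known facts.

\begin{theorem}[\cite{She,KOS}]\label{th:known}
Let $p$ be an interior point of $N$.
\begin{enumerate}
\item There is a unique ergodic Gibbs measure $\mu_p$ of slope $p$, and it is tail trivial. Uniqueness also holds with $\Z^2$ replaced by $(2\Z)^2$.
\item If $B^\perp\in\partial\sigma(p)$, the dimer measures on $\cG/n\Z^2$ with weights $\nu_B$ converge locally to $\mu_p$.
\item The function $\sigma$ is convex. If $p\notin\Z^2$, it is smooth near $p$ with positive definite Hessian.
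\item If $s$ is gaseous, then $s\in\Z^2$ and $\cO$ is the closure of a bounded component of the complement of the amoeba. Every zero $z$ of $P$ with $\log|z|\in\cO$ is real.
\end{enumerate}
\end{theorem}

For (1) and (2), see \cite[Theorem 9.1.1]{She} and \cite[Theorems 2.1 and 3.6]{KOS}. The statement about $(2\Z)^2$ is the same theorem for a larger fundamental domain. For (3) and (4), see \cite[Corollary 3.7, Theorem 4.1 and Section 5]{KOS}. The Hessian is non-degenerate because $\sigma$ solves a Monge--Amp\`ere equation. The zeros are real because $\{P=0\}$ is a Harnack curve, so only real points lie over the boundary of its amoeba; see also \cite{MR}.

\emph{From now on a gaseous slope $s$ is fixed.} Choose $\kappa_0\in(0,1)$ and $c_0>0$ such that $D(s,\kappa_0+2c_0)\subset N$. For $0<|q|\le\kappa_0$ define $B_q$ by $B_q^\perp=\nabla\sigma(s+q)$. The map $q\mapsto B_q$ is smooth and bounded. By upper semicontinuity of the subdifferential,
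\begin{equation}\label{eq:BtoO}
\operatorname{dist}(B_q,\cO)\to0\qquad\text{as } q\to0 .
\end{equation}
Given a domain $\La$ that contains $D_R$, we write
\[
u(x)=\E_\La[h(x)-h(0)]-s\cdot x,\qquad u_q(x)=u(x)-q\cdot x,\qquad x\in D_R .
\]
Unless stated otherwise, the constants $c,C$ depend only on $\cG,\nu,s$ and these choices.

\section{Main results}\label{sec:main}

\subsection{Local statistics}
The first result needs only macroscopic information on the expected height.

\begin{theorem}\label{th:main}
Let $s$ be gaseous, let $E$ be an event depending on finitely many edges, and let $\theta>0$. There exist $\eps>0$ and $R_0$ such that the following holds. If $R\ge R_0$, the domain $\La$ contains $D_R$, and $|u|\le\eps R$ on $D_R$, then
\[
|\Pp_\La(E)-\mu_s(E)|\le\theta .
\]
\end{theorem}

This gives the prediction described in the introduction.

\begin{corollary}\label{cor:shape}
Let $\Omega\subset\R^2$ be open and $x_0\in\Omega$. Let $\La_n$ be domains containing $n\Omega$, with random covers $M_n$ and height functions $h_n$. Suppose that $n^{-1}(h_n(nx)-h_n(nx_0))$ converges in probability, uniformly near $x_0$, to a deterministic function $\mathfrak h(x)$. Suppose also that $\mathfrak h$ is differentiable at $x_0$ and that $\nabla\mathfrak h(x_0)=s$ is gaseous. Then for any $t_n\in\Z^2$ with $t_n/n\to x_0$, the law of $M_n-t_n$ converges locally to $\mu_s$.
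\end{corollary}

The convergence of the heights is supplied by the variational principle \cite{CKP,Kuc}. We do not require $\mathfrak h$ to be affine near $x_0$, so the corollary also applies on the boundary between the liquid and gaseous regions.

\subsection{Uniqueness}
Theorem \ref{th:known} characterizes $\mu_s$ among translation invariant measures. The next result removes that restriction.

\begin{theorem}\label{th:unique}
Let $s$ be gaseous and let $\mu$ be a Gibbs measure. Suppose that along some sequence $R_n\to\infty$,
\[
R_n^{-1}\sup_{x\in D_{R_n}}|h(x)-h(0)-s\cdot x|\to0\qquad\text{in $\mu$-probability.}
\]
Then $\mu=\mu_s$.
\end{theorem}

Thus a gaseous facet carries no Gibbs state with one step, with finitely many steps, or with a sparse infinite family of steps.

\begin{remark}
The analogous statement fails on the boundary of $N$. On the honeycomb lattice, take the cover whose dimers are all parallel, and shift the dimers along one infinite zigzag path. The height changes by a bounded amount. The new cover uses only two edge directions, so it admits no finite rearrangement, and the point mass on it is a Gibbs measure.
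\end{remark}

\subsection{A local law}
Call a function \emph{$(k,\rho)$-Lipschitz} on a set if its values at any two points $x,y$ of the set differ by at most $k|x-y|+\rho$.

\begin{theorem}\label{th:local}
For every $\kappa>0$ there exist $\rho_*,\eps,R_0>0$ such that the following holds. If $R\ge R_0$, the domain $\La$ contains $D_R$, and $|u|\le\eps R$ on $D_R$, then $u$ is $(\kappa,\rho_*)$-Lipschitz on $D_{R/2}$.
\end{theorem}

The point is that $\rho_*$ does not depend on $R$. This is a discrete counterpart, at a gaseous slope, of the gradient continuity for limit shapes proved by De Silva and Savin \cite{DS}. We do not use their result. Our theorems concern gaseous slopes only, and we obtain no rate of convergence.

\subsection{Proof ideas}
Our comparison of independent samples is in the spirit of Caputo and Ganguly \cite{CG}, who identify an unknown Gibbsian line ensemble with a reference ensemble. They first bootstrap a weak tightness hypothesis into uniform estimates. They then sample the two ensembles independently, find a random domain on whose boundary the order of the samples is reversed, and resample inside it.

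We compare the unknown cover with independent samples of $\mu_{s+q}$, for small $q\neq0$. The regions where the order of two surfaces is reversed are bounded by their lines. If such a region is bounded, resampling flips it with a fair coin, as in the cluster swapping of \cite{She} and the double-dimer comparison of \cite{Las}. The useful information is in the long lines. Exchanging the two samples along part of a line leaves two vertices unmatched in each. The presence of the line therefore gives a \emph{lower bound} on a monomer correlation of the unknown measure. Monomer correlations satisfy a triangle inequality, so these lower bounds cannot add up to much around a closed curve.

This has two consequences. First, the lines cannot run backwards for long. Hence a steep chord of the unknown surface can be joined to two opposite points of a large circle by disjoint paths, one high and one low. As $q$ turns once around the origin, this configuration would have to twist once and return to its initial state, which is impossible. Iterating over scales gives Theorem \ref{th:local}. Counting level lines against a family of exact solutions is a classical route to gradient bounds in the plane; see for example \cite{FO}. Proving a local law before the local statistics is also the strategy of \cite{Agg}.

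Second, the triangle inequality turns lower bounds into upper bounds. These show that the inverse Kasteleyn matrix grows no faster than $\cO$ allows. The last step is algebraic and has no analogue in \cite{CG}: because the spectral curve is real over $\cO$, an inverse with this growth must be periodic.

\subsection{Organization of the article}
Section \ref{sec:exchange} collects the estimates obtained from two independent samples. Section \ref{sec:local} proves the local law, and Section \ref{sec:monomer} bounds the monomer correlations. The remaining results are proved in Section \ref{sec:unique}.

\section{A first exchange argument}\label{sec:exchange}

\subsection{Bounded reversal domains}
For two matchings and a disc $U$, let $\varphi_U(x)$ be the number of counterclockwise lines minus the number of clockwise lines, among the closed lines that lie in $U$ and surround $x$. The level lines of $h_M-h_{M'}-\varphi_U$ are then the lines of $(M,M')$ other than the closed ones in $U$.

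\begin{lemma}\label{lem:flip}
Let $M,M'$ be independent and Gibbs in a disc $U$ of radius $r\ge1$. Then for all $x$ and all $t>0$,
\[
\Pp(|\varphi_U(x)|>t)\le2e^{-ct^2/r}.
\]
\end{lemma}

\begin{proof}
Exchanging $M$ and $M'$ along a closed line in $U$ reverses that line, and preserves the union of the matchings and the product of their weights. So, given the union, the closed lines in $U$ are oriented by independent fair coins. At most $Cr$ of them surround $x$, since they are disjoint and all meet a fixed ray from $x$. Hoeffding's inequality concludes.
\end{proof}

The same coins give a concentration bound of the kind proved in \cite{CEP}.

\begin{lemma}\label{lem:conc}
Let $X=h(x)-h(y)$. Under $\Pp_\La$, where $\La$ contains the segment $[x,y]$, and under $\mu_p$, where $p$ is interior to $N$,
\[
\Pp(|X-\E X|>t)\le2\exp\Big(-\frac{ct^2}{1+|x-y|}\Big).
\]
Under $\mu_p$ one has $|\E X-p\cdot(x-y)|\le C$.
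\end{lemma}

\begin{proof}
Take two independent samples of $\Pp_\La$, and call $X'$ the value of $X$ for the second. All their lines are closed. Given their union, $X-X'$ is a sum of independent fair signs, one for each line separating $x$ from $y$. There are at most $C(1+|x-y|)$ such lines. By Jensen's inequality,
\[
\E e^{\lambda(X-\E X)}\le\E e^{\lambda(X-X')}\le e^{C\lambda^2(1+|x-y|)},
\]
which gives the tail bound. For $\mu_p$, apply this conditionally on the cover outside a large disc. As the disc grows, the conditional mean of $X$ tends to $\E X$ by tail triviality. The last assertion follows from the definition of the slope.
\end{proof}

We also need a finite energy property, which follows from the usual extension argument for height functions.

\begin{lemma}\label{lem:energy}
There is $r_0$ such that the following holds for $r\ge r_0$. Let $e$ be an edge with position $z$, let $|p-s|\le\kappa_0$, and let $M$ be Gibbs in $D(z,3r)$. Suppose that with probability at least $1/2$,
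\begin{equation}\label{eq:flat}
|h(x)-h(z)-p\cdot(x-z)|\le c_0r\qquad\text{for all }x\in D(z,2r).
\end{equation}
Then $\Pp(e\in M)\ge c(r)>0$.
\end{lemma}

\begin{proof}
Take all heights integer-valued, and assume \eqref{eq:flat}. Let $h_e$ be the height function of a cover containing $e$, normalized to agree with $h$ on one face next to $e$. For each vertex $s_i$ of $N$, take two height functions $h_i^-,h_i^+$ of a periodic cover of slope $s_i$. Normalize them so that
\[
h_e-C\le h_i^-\le h_e\le h_i^+\le h_e+C
\]
on the two faces next to $e$. Put $h^\uparrow=\max(h_e,\max_ih_i^-)$ and $h^\downarrow=\min(h_e,\min_ih_i^+)$.

Since $D(p,2c_0)\subset N$, we have
\[
h^\uparrow(x)\ge h(z)+p\cdot(x-z)+2c_0|x-z|-C,
\]
and the symmetric upper bound holds for $h^\downarrow$. Hence $h^\downarrow<h<h^\uparrow$ for $r\le|x-z|\le2r$, if $r_0$ is large. The height function $\max(\min(h,h^\uparrow),h^\downarrow)$ equals $h$ on this annulus and equals $h_e$ next to $e$. So on the event \eqref{eq:flat} the cover can be changed inside $D(z,2r)$ to contain $e$. The Gibbs property gives the claim.
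\end{proof}

\subsection{Monomers}
Consider a finite weighted bipartite graph that has a dimer cover, such as a domain or a torus. Let $Z$ be its partition function, and $Z(w,b)$ that of the graph with $w$ and $b$ removed. The \emph{monomer correlation} is $G(w,b)=Z(w,b)/Z$. If $wb$ is an edge, then $\nu(wb)G(w,b)=\Pp(wb\in M)$. For edges $e=wb$ and $e'=w'b'$, set
\[
g(e,e')=\log G(w,b')\in[-\infty,\infty).
\]
The next lemma is a path switching inequality of the type found in \cite{KRS,Kuo}. Its constant depends only on a lower bound for the weights.

\begin{lemma}\label{lem:triangle}
For all edges $e,e',e''$,
\begin{equation}\label{eq:triangle}
g(e,e')+g(e',e'')\le g(e,e'')+C,\qquad g(e,e)\le C .
\end{equation}
Consequently, for any edges $e_1,\dots,e_k$, with $e_{k+1}=e_1$,
\begin{equation}\label{eq:cycle}
\sum_{i=1}^k g(e_i,e_{i+1})\le Ck .
\end{equation}
\end{lemma}

\begin{proof}
The second bound in \eqref{eq:triangle} holds because probabilities are at most one. For the first, we show that if $w'b$ is an edge, then
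\[
G(w,b)\,G(w',b')\le\frac{2}{\nu(w'b)}\,G(w,b').
\]
This is clear if $w=w'$ or $b=b'$. Otherwise, superpose a matching that misses exactly $w,b$ and one that misses exactly $w',b'$. By parity, the alternating path starting at $w$ ends at $b$ or at $w'$. Exchange the two matchings along it.

In the first case we obtain a cover and a matching that misses all four vertices. In the second we obtain matchings that miss $w',b$ and $w,b'$ respectively. In both cases, adding the edge $w'b$ produces a cover and a matching that misses exactly $w,b'$. Each of the two maps is injective and multiplies the weight by $\nu(w'b)$.
\end{proof}

If $e$ and $e'$ share a vertex, then the white endpoint of $e$ and the black endpoint of $e'$ form one of these two edges. So \eqref{eq:triangle} gives the following. If $e_0,\dots,e_k$ are edges with probability at least $c$, and consecutive ones share a vertex, then
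\begin{equation}\label{eq:chain}
g(e_0,e_k)\ge-C(k+1),
\end{equation}
where $C$ also depends on $c$ and on an upper bound for the weights.

\subsection{Long lines}
We now exchange the unknown cover with a reference cover along part of a line. From here on, $G$ and $g$ refer to the domain $\La$.

\begin{lemma}\label{lem:path}
Let $M\sim\Pp_\La$ and $M'\sim\mu_{s+q}$ be independent, with $0<|q|\le\kappa_0$. Let $e,e'$ be edges of $\La$. The probability that $e,e'\in M$ and that a line of $(M,M')$ leads from $e$ to $e'$ within $\La$ is at most
\[
C\exp\big(g(e,e')-B_q\cdot(e'-e)\big).
\]
\end{lemma}

\begin{proof}
Write $B=B_q$. Let $G_n,g_n$ refer to the torus $\cG/n\Z^2$ with weights $\nu_B$. We first show that
\begin{equation}\label{eq:torus}
G_n\le C\qquad\text{for all large }n .
\end{equation}
By Lemmas \ref{lem:conc} and \ref{lem:energy}, all edges have probability at least $c$ under $\mu_{s+q}$, uniformly in $q$. By Theorem \ref{th:known}(2) the same holds on large tori.

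Let $a,a'$ be edges of the torus and let $t\in\Z^2$. Apply \eqref{eq:cycle} to $a,a+t,\dots,a+nt=a$. Translation invariance gives $g_n(a,a+t)\le C$. Choose $t$ so that $a+t$ is within bounded distance of $a'$. Then \eqref{eq:triangle} and \eqref{eq:chain} give
\[
g_n(a,a')\le g_n(a,a+t)-g_n(a',a+t)+C\le C,
\]
which proves \eqref{eq:torus}.

The event in the lemma is local, so it suffices to treat $M'$ sampled on a large torus. The case $e=e'$ is immediate. Otherwise let the piece of line be $w_0b_0w_1b_1\dots w_kb_k$, where $w_ib_i\in M$, $b_iw_{i+1}\in M'$, $e=w_0b_0$ and $e'=w_kb_k$.

In $M$, replace all the edges $w_ib_i$ by the edges $b_iw_{i+1}$. In $M'$, replace the edges $b_iw_{i+1}$ by the edges $w_ib_i$ with $0<i<k$. The resulting matchings $\widetilde M$ and $\widetilde M'$ miss exactly $w_0,b_k$ and $w_k,b_0$ respectively. The map is injective, since the path is recovered by following $\widetilde M$ and $\widetilde M'$ alternately from $b_0$. Furthermore,
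\[
\nu(M)\,\nu_B(M')=\nu(\widetilde M)\,\nu_B(\widetilde M')\,\nu(e)\,\nu(e')\,e^{B\cdot(b_0-w_k)}.
\]
Summing, the probability is at most $C\,G(w_0,b_k)\,G_n(w_k,b_0)\,e^{-B\cdot(e'-e)}$. Now use \eqref{eq:torus}.
\end{proof}

The functions $u$ and $g$ are deterministic. To study them, one good realization of the covers is enough.

\begin{lemma}\label{lem:good}
Let $\cA$ be a compact subset of $\{0<|q|\le\kappa_0\}$, let $L\ge L_0(\cA)$, and put $\delta=L^{3/5}$. Suppose that $\La$ contains $D(z_0,L)$, and let $\DD\subset D(z_0,L)$ be a disc of radius at least one. There exist a cover $M$ of $\La$ and covers $M_q$ of $\cG$, for $q\in\cA$, such that for every $q\in\cA$:
\begin{enumerate}
\item[(a)] With a suitable additive constant, $\Delta_q=h_M-h_{M_q}$ satisfies $|\Delta_q-u_q|\le\delta$ on $D(z_0,L)$.
\item[(b)] If $e,e'\in M$ and a line of $(M,M_q)$ leads from $e$ to $e'$ inside $D(z_0,L)$, then
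\[
g(e,e')\ge B_q\cdot(e'-e)-\delta .
\]
\item[(c)] The function $\varphi_\DD$ of the pair $(M,M_q)$ satisfies $|\varphi_\DD|\le\delta$ everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a $1/L$-net of $\cA$ with at most $CL^2$ points. Sample $M\sim\Pp_\La$ and, for $q$ in the net, $M_q\sim\mu_{s+q}$, all independently. We check the three properties with $\delta/2$ in place of $\delta$.

For (a) and (c), use Lemmas \ref{lem:conc} and \ref{lem:flip} and a union bound over the faces and the net. The failure probability is at most $CL^4e^{-cL^{1/5}}$. For (b), Lemma \ref{lem:path} shows that a pair $e,e'$ violating the inequality is joined by a line with probability at most $Ce^{-\delta/2}$. The failure probability is therefore at most $CL^6e^{-\delta/2}$. So a good realization exists.

For general $q\in\cA$, use the cover attached to the nearest point of the net. This changes the errors by a constant depending on $\cA$.
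\end{proof}

\section{The local law}\label{sec:local}

We may assume that $100\kappa\le\kappa_0$. In this section constants may depend on $\kappa$, and
\[
\cA=\{q:\ \kappa/2\le|q|\le100\kappa\}.
\]
The following proposition reduces the additive error in a Lipschitz bound, at a small cost in the Lipschitz constant.

\begin{proposition}\label{pro:step}
There exist $\eta_*\in(0,\kappa/4]$ and $\bar\rho$ with the following property. Let
\[
k\in[\kappa/2,\kappa],\qquad\rho\ge\bar\rho,\qquad\rho^{-1/100}\le\eta\le\eta_*,\qquad L=\rho\eta^{-8}.
\]
Suppose that $\La$ contains $D(x,L)$ and that $u$ is $(k,\rho)$-Lipschitz there. Then
\[
u(y)-u(x)\le(k+\eta)|y-x|+\rho^{3/4}\qquad\text{whenever }|y-x|\le\rho/\eta .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:local} assuming Proposition \ref{pro:step}]
For $|y-x|\ge\rho/\eta$ one has $k|y-x|+\rho\le(k+\eta)|y-x|$. So the proposition turns a $(k,\rho)$-Lipschitz bound on $D_r$ into a $(k+\eta,\rho^{3/4})$-Lipschitz bound on $D_{r-L}$.

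Take $\eps=\eta_*^8/16$. We start from $k_0=\kappa/2$ and $\rho_0=2\eps R$ on $D_R$. In the first step use $\eta_0=\eta_*$, so that $L_0=R/8$. Afterwards put
\[
\rho_j=\rho_{j-1}^{3/4},\qquad\eta_j=\rho_j^{-1/100},\qquad L_j=\rho_j^{1.08},
\]
and continue as long as $\rho_j\ge\rho_*$.

If $\rho_*\ge\bar\rho$ is large enough, then $\sum_{j\ge1}\eta_j\le C\rho_*^{-1/100}\le\eta_*$. If $R$ is large, then $\sum_{j\ge1}L_j\le C\rho_0^{0.81}\le R/8$. So every step is permitted, the Lipschitz constant stays at most $\kappa$, and the radius stays at least $R/2$. At the end the additive error is less than $\rho_*$.
\end{proof}

The rest of the section proves Proposition \ref{pro:step}. We first produce lines with a prescribed course and assemble some of them into small circuits. The circuits let us pass from one line to another at a controlled cost, so that \eqref{eq:cycle} can be used to rule out backtracking. The proof ends with the winding argument.

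\subsection{Lines with a prescribed course}
For $q\ne0$ let $n_q=-q/|q|$, and let $v_q$ be the unit vector with $v_q^\perp=n_q$. We call $v_q$ the \emph{forward} direction. If $u$ is $(k,\rho)$-Lipschitz and $|q|>k$, then for $t\ne0$,
\begin{equation}\label{eq:cone}
\operatorname{sign}(t)\,\big(u_q(z+av_q+tn_q)-u_q(z)\big)\ge(|q|-k)|t|-k|a|-\rho .
\end{equation}
The next lemma holds for any compact set $\cA$ as in Lemma \ref{lem:good}.

\begin{lemma}\label{lem:cross}
Take the covers of Lemma \ref{lem:good}, and suppose that $u$ is $(k,\rho)$-Lipschitz on $D(z_0,L)$, with $\rho\ge\delta$. Let $q\in\cA$ with $|q|>k$, and suppose that the rectangle
\[
\{z+av_q+tn_q:\ |a|\le A,\ |t|\le T\},\qquad T=\frac{kA+4\rho}{|q|-k},
\]
lies in $D(z_0,L/2)$. Then a piece of a line of $(M,M_q)$ crosses the rectangle from the side $a=-A$ to the side $a=A$. Along this piece, $|u_q-u_q(z)|\le2\delta$.
\end{lemma}

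\begin{proof}
Consider the lines that separate $\{\Delta_q\ge u_q(z)\}$ from its complement. By Lemma \ref{lem:good}(a), $|u_q-u_q(z)|\le\delta+C\le2\delta$ on them. By \eqref{eq:cone}, $u_q-u_q(z)$ is at least $3\delta$ on the side $t=T$ and at most $-3\delta$ on the side $t=-T$. So these lines avoid both sides and separate one from the other.

Some piece therefore joins the two remaining sides. The one closest to the side $t=T$ has the larger values of $\Delta_q$ on the side of $t=T$. Since a line has the larger values on its left, this piece is directed forward.
\end{proof}

We now place ourselves in the setting of Proposition \ref{pro:step}. Define
\[
r_1=\rho\eta^{-2},\qquad r_2=\rho\eta^{-4},\qquad\ell=\rho\eta^{-6},\qquad\DD=D(x,\ell).
\]
We take $\eta_*$ small and then $\bar\rho$ large, as required below. Note that $\delta=L^{3/5}\le\rho^{0.65}$.

Moving $x$ and $y$ slightly changes $u$ by at most a constant, so we may assume that they are interior to faces. Changing $\ell$ slightly, we may also assume that $\partial\DD$ contains no vertex and is transversal to the edges. Fix the covers given by Lemma \ref{lem:good} for $D(x,L)$ and $\DD$.

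\begin{lemma}\label{lem:circuit}
For every $z\in\DD$ there is a closed directed curve $\Gamma(z)\subset D(z,3r_1)\setminus D(z,r_1/2)$ that winds once around $z$ and consists of four pieces of lines. Any two edges $e,e'\in M$ on $\Gamma(z)$ satisfy $g(e,e')\ge-Cr_1$.
\end{lemma}

\begin{proof}
Take the four vectors $q$ of length $100\kappa$ along the coordinate axes. For each of them, apply Lemma \ref{lem:cross} with centre $z-r_1n_q$ and $A=2r_1$. Then $T\le r_1/10$. We obtain four pieces of lines that run counterclockwise along the sides of a square centred at $z$, and overshoot its corners.

Split each piece at its first visit to $a=0$. The second half of one piece and the first half of the next cross the small square around a corner in perpendicular directions. So they meet, and by \eqref{eq:share} they share an edge of $M$. Let $\Gamma(z)$ consist of the portions between these four edges. It lies in the stated annulus and winds once around $z$.

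One can go from $e$ to $e'$ along $\Gamma(z)$ using at most five pieces of lines, each of diameter at most $6r_1$. The bound on $g$ follows from Lemma \ref{lem:good}(b) and \eqref{eq:triangle}.
\end{proof}

\subsection{Lines do not backtrack}

\begin{lemma}\label{lem:forward}
Let $|p|=k+\eta$. Suppose that a line of $(M,M_p)$ leads from $z$ to $z'$ inside $\DD$, with $|z'-z|\ge r_2$. Then $(z'-z)\cdot v_p>0$.
\end{lemma}

\begin{proof}
Write $z'-z=d\xi$, with $\xi$ a unit vector, and suppose that $\xi\cdot v_p\le0$. Since $\xi\cdot v_p=\xi^\perp\cdot n_p$, this means that $p\cdot\xi^\perp\ge0$.

We first choose a slope for a return path. The points $z,z'$ lie on one level line of $\Delta_p$, so $|u_p(z')-u_p(z)|\le3\delta$. Hence
\[
|p\cdot\xi|\le k+4\rho/d\le k+\eta/4 .
\]
There is therefore a vector $q$ with
\[
q\cdot\xi=p\cdot\xi,\qquad q\cdot\xi^\perp>0,\qquad|q|=k+\eta/2 .
\]
We have $p-q=t\xi^\perp$ with $t\ge\eta/2$, and the segment $[q,p]$ lies in $\cA$. By Theorem \ref{th:known}(3),
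\begin{equation}\label{eq:gain}
(B_p-B_q)\cdot\xi=\big(\nabla\sigma(s+p)-\nabla\sigma(s+q)\big)\cdot\xi^\perp\ge c\eta .
\end{equation}

Next we construct the return path. Note that $u_q(z')-u_q(z)=u_p(z')-u_p(z)$, and that
\[
0<(z-z')\cdot v_q\le2\ell .
\]
Apply Lemma \ref{lem:cross} to $q$, with centre $z'$ and $A=2\ell$. Here $T\le C\ell/\eta$, so the rectangle lies in $D(x,L/2)$. On the resulting piece of line, $u_q$ is within $5\delta$ of both $u_q(z')$ and $u_q(z)$.

This piece crosses the straight line $z'+\R n_q$, and later the straight line $z+\R n_q$. By \eqref{eq:cone}, the crossing points are within distance $12\rho/\eta<r_1/2$ of $z'$ and $z$ respectively.

The original line meets $\Gamma(z)$ and then $\Gamma(z')$. By \eqref{eq:share} it does so in edges $e_1,e_2\in M$. Likewise, the return path meets $\Gamma(z')$ and then $\Gamma(z)$, in edges $e_3,e_4\in M$. Lemma \ref{lem:good}(b) and Lemma \ref{lem:circuit} give
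\begin{align*}
g(e_1,e_2)&\ge d\,B_p\cdot\xi-Cr_1, & g(e_2,e_3)&\ge-Cr_1,\\
g(e_3,e_4)&\ge-d\,B_q\cdot\xi-Cr_1, & g(e_4,e_1)&\ge-Cr_1 .
\end{align*}
Adding these and using \eqref{eq:cycle} and \eqref{eq:gain}, we get $c\eta d\le Cr_1$. But $\eta d\ge\eta r_2=r_1/\eta$, which is a contradiction when $\eta_*$ is small.
\end{proof}

Define the poles $x_p^\pm=x\pm\ell n_p\in\partial\DD$. The next statement no longer involves the random covers.

\begin{lemma}\label{lem:arms}
Let $|p|=k+\eta$, and let $y\in D(x,\rho/\eta)$ be interior to a face. There is a path in $\DD$ from $y$ to $x_p^+$ on which $u_p\ge u_p(y)-4\delta$. There is also a path in $\DD$ from $y$ to $x_p^-$ on which $u_p\le u_p(y)+4\delta$.
\end{lemma}

\begin{proof}
We prove the first assertion; the second is symmetric. Put $H=\Delta_p-\varphi_\DD$. By Lemma \ref{lem:good}(a) and (c), $|H-u_p|\le2\delta$ on $\DD$.

Let $\Sigma$ be the part in $\DD$ of the lines that separate $\{H\ge H(y)\}$ from its complement. The closed lines in $\DD$ have been removed, so $\Sigma$ is a union of disjoint arcs with endpoints on $\partial\DD$. On $\Sigma$ we have $|u_p-u_p(y)|\le5\delta$. Let $V$ be the component of $y$ in $\DD\setminus\Sigma$. On $V$ we have $H\ge H(y)$, and hence $u_p\ge u_p(y)-4\delta$. It remains to show that $x_p^+\in V$.

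We have $|u_p(y)-u_p(x)|\le C\rho/\eta$. So \eqref{eq:cone} shows that $\Sigma$ avoids the following two sets:
\begin{itemize}
\item the segment from $y'=x+r_2n_p$ to $x_p^+$;
\item the points $z\in\partial\DD$ with $|(z-x)\cdot v_p|\le r_2$.
\end{itemize}
Indeed, $|u_p-u_p(y)|$ is at least $\eta r_2-C\rho/\eta$ on the first set and at least $\eta\ell/2-Cr_2$ on the second. Both bounds exceed $5\delta$.

Suppose that $x_p^+\notin V$. Then some arc $\gamma$ of $\Sigma$ bounds $V$ and separates $y$ from $x_p^+$. The set $V$ lies on the left of $\gamma$, so $x_p^+$ lies on its right. The arc must meet the segment $[y,y']$, at a point $\zeta$ with $|\zeta-x|\le r_2$.

Let $z_-$ and $z_+$ be the initial and final points of $\gamma$. Lemma \ref{lem:forward} gives $(\zeta-z_-)\cdot v_p>0$ and $(z_+-\zeta)\cdot v_p>0$. Since $z_\pm$ are not in the second set above, it follows that
\[
(z_--x)\cdot v_p<0<(z_+-x)\cdot v_p .
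\]
A simple arc in $\DD$ with such endpoints has $x_p^+$ on its left. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{pro:step}}
Since $20\delta+C\le\rho^{3/4}$, it suffices to rule out the inequality
\[
u(y)-u(x)>(k+\eta)|y-x|+20\delta .
\]
Suppose that it holds. Then $u_p(y)-u_p(x)>20\delta$ for every $p$ on the circle $|p|=k+\eta$.

For each such $p$, Lemma \ref{lem:arms} gives paths $\alpha_p,\beta_p:[0,1]\to\DD$ with the following properties. The path $\alpha_p$ goes from $y$ to $x_p^+$, and $u_p\ge u_p(y)-4\delta$ on it. The path $\beta_p$ goes from $x$ to $x_p^-$, and $u_p\le u_p(x)+4\delta$ on it. The two paths are disjoint. Let $\Theta_p$ be the net change in the argument of $\alpha_p(t)-\beta_p(t)$ as $t$ goes from $0$ to $1$.

We claim that for $p,p'$ on the circle with $|p-p'|\le\delta/\ell$,
\begin{equation}\label{eq:twist}
\Theta_{p'}-\Theta_p=\text{the small signed angle from $n_p$ to $n_{p'}$.}
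\end{equation}
Form a loop $\alpha$ by following $\alpha_p$, then the short arc of $\partial\DD$ from $x_p^+$ to $x_{p'}^+$, and then $\alpha_{p'}$ backwards. Form $\beta$ in the same way from $\beta_p$ and $\beta_{p'}$, keeping the two loops antipodal along the short arcs.

On $\DD$, the function $u_p-u_{p'}$ differs from its value at $x$ by at most $\delta$. Using this on the paths, and \eqref{eq:cone} on the short arcs, we obtain
\[
u_p\ge u_p(y)-6\delta\ \text{ on }\alpha,\qquad u_p\le u_p(x)+6\delta\ \text{ on }\beta .
\]
So the two loops are disjoint, and $(a,b)\mapsto\alpha(a)-\beta(b)$ maps a torus into $\R^2\setminus\{0\}$.

Fix $b$ with $\beta(b)\in\partial\DD$. As $a$ varies, $\alpha(a)-\beta(b)$ stays in a closed half-plane, so its winding number is zero. The same holds with the roles of the loops exchanged. The diagonal of the torus is homologous to the sum of these two circles. Hence $t\mapsto\alpha(t)-\beta(t)$ has winding number zero, which is \eqref{eq:twist}.

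Finally, sum \eqref{eq:twist} over a fine subdivision of the circle $|p|=k+\eta$. The left sides add up to $0$ and the right sides add up to $2\pi$. This contradiction proves the proposition. \qed

\section{Monomer correlations}\label{sec:monomer}

In this section and the next, $\La_n$ is a sequence of domains such that
\begin{equation}\label{eq:seq}
\La_n\text{ contains }D_{R_n},\qquad R_n\to\infty,\qquad R_n^{-1}\sup_{D_{R_n}}|u^{(n)}|\to0 .
\end{equation}
Here $u^{(n)}$ is the function $u$ of $\La_n$. Let $\tau(v)=\max_{B\in\cO}B\cdot v$ be the support function of $\cO$.

\begin{proposition}\label{pro:growth}
For every $\theta>0$ there is $A_\theta$ such that for all vertices $w,b$,
\[
\limsup_{n\to\infty}G_{\La_n}(w,b)\le A_\theta\exp\big(\tau(b-w)+\theta|b-w|\big).
\]
\end{proposition}

We first get a crude exponential bound from finite energy. The sharp rate then comes from a single line running from near $b$ to near $w$.

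\begin{proof}
We drop $n$ from the notation. Apply Theorem \ref{th:local} with $\kappa=c_0/4$. Together with Lemma \ref{lem:conc}, it shows that the hypothesis of Lemma \ref{lem:energy} holds throughout $D_{R_n/3}$, with $p=s$ and a fixed $r$. So all edges there have probability at least $c$. By \eqref{eq:chain} and \eqref{eq:cycle},
\begin{equation}\label{eq:crude}
|g(e,e')|\le C(1+|e-e'|)\qquad\text{for all edges }e,e'\text{ in }D_{R_n/4}.
\end{equation}
The constants $C$ in this proof do not depend on $\theta$.

Let $\theta<1/10$. By \eqref{eq:BtoO}, we can choose $\kappa_1\le\kappa_0$ such that $\operatorname{dist}(B_q,\cO)\le\theta$ when $|q|=\kappa_1$. Put $k=\theta\kappa_1$. By Theorem \ref{th:local}, for large $n$ the function $u$ is $(k,\rho_*)$-Lipschitz on $D_{R_n/2}$, where $\rho_*$ depends on $\theta$ but not on $n$.

Fix edges $e,e'$ at distance $d\ge d_0(\theta)$, where $d_0(\theta)$ is large, and then take $n$ large. Use Lemma \ref{lem:good} on $D(e',4d)$, with $\cA=\{|q|=\kappa_1\}$. Then $\rho_*\le\delta\le\theta d$. Choose $q\in\cA$ with $v_q=(e-e')/d$.

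Apply Lemma \ref{lem:cross} with centre $e'$, $A=d$ and $\rho=\delta$. For $d_0$ large we have $T\le2\theta d$. So a line of $(M,M_q)$ leads from an edge $e_1\in M$ to an edge $e_2\in M$, where
\[
|e_1-e'|\le3\theta d,\qquad|e_2-e|\le3\theta d .
\]
By \eqref{eq:triangle}, \eqref{eq:crude} and Lemma \ref{lem:good}(b),
\[
g(e',e)\ge g(e',e_1)+g(e_1,e_2)+g(e_2,e)-C\ge B_q\cdot(e-e')-C\theta d .
\]
Now \eqref{eq:cycle} reverses the inequality:
\[
g(e,e')\le C-g(e',e)\le\tau(e'-e)+C\theta d .
\]
Pairs at distance less than $d_0(\theta)$ are covered by \eqref{eq:crude}. Take $e$ incident to $w$ and $e'$ incident to $b$, and rename $\theta$.
\end{proof}

\section{Uniqueness}\label{sec:unique}

We show that any inverse of $K$ with the growth just obtained is periodic, and then appeal to the uniqueness of periodic Gibbs measures.

\subsection{Inverses of slow growth are periodic}

\begin{proposition}\label{pro:periodic}
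Let $J(b,w)$ satisfy $KJ=I$ and $JK=I$ on $\cG$. Suppose that for every $\theta>0$,
\[
|J(b,w)|\le A_\theta\exp\big(\tau(b-w)+\theta|b-w|\big).
\]
Then $J(b+t,w+t)=J(b,w)$ for all $t\in(2\Z)^2$.
\end{proposition}

\begin{proof}
For $b,w$ in the fundamental domain and $t,y\in\Z^2$, put
\[
F_{bw}(t,y)=J(b+t+y,\,w+t).
\]
The weight $W_\theta(y)=e^{\tau(y)+\theta|y|}$ is submultiplicative. Let $\mathcal B_\theta$ be the commutative Banach algebra of series
\[
\sum_{t,y}a(t,y)\,\omega^tz^y\qquad\text{with}\qquad\sum_{t,y}|a(t,y)|\,W_\theta(y)<\infty .
\]
Its characters are the evaluations at the points of the compact set
\[
X_\theta=\{(\omega,z):\ |\omega_1|=|\omega_2|=1,\ \operatorname{dist}(\log|z|,\cO)\le\theta\}.
\]
The algebra acts on functions $F(t,y)=O(W_\theta(y))$, with $\omega^tz^y$ acting as the shift by $(t,y)$. Each $F_{bw}$ is such a function.

The identities $KJ=I$ and $JK=I$ read
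\[
\sum_b\widehat K_{w'b}(z)\,F_{bw}=\ind_{w'=w}\ind_{y=0},\qquad\sum_w\widehat K_{wb'}(z/\omega)\,F_{bw}=\ind_{b'=b}\ind_{y=0},
\]
where $z/\omega=(z_1/\omega_1,z_2/\omega_2)$. Multiplying by the adjugate matrices, we see that
\begin{equation}\label{eq:indep}
P(z)F_{bw}\ \text{ and }\ P(z/\omega)F_{bw}\ \text{ do not depend on }t .
\end{equation}

Let $\chi(\omega)$ be a smooth function on the unit torus that vanishes near the four points $(\pm1,\pm1)$. Choose another such function $\chi_1$, equal to one on the support of $\chi$. Both have summable Fourier coefficients, so both belong to $\mathcal B_\theta$.

Suppose that $P(z)=P(z/\omega)=0$ at a point of $X_0$. By Theorem \ref{th:known}(4), both $z$ and $z/\omega$ are real. Hence $\omega\in\{\pm1\}^2$ and $\chi_1(\omega)=0$. So the three functions
\[
P(z),\qquad P(z/\omega),\qquad1-\chi_1(\omega)
\]
have no common zero on $X_0$. By compactness, they have none on $X_\theta$ for some $\theta>0$. They then lie in no maximal ideal of $\mathcal B_\theta$, so there are $a_1,a_2,a_3\in\mathcal B_\theta$ with
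\[
1=a_1P(z)+a_2P(z/\omega)+a_3(1-\chi_1).
\]
Multiply this by $\chi$ and apply it to $F_{bw}$. The last term vanishes because $\chi(1-\chi_1)=0$. The first two vanish by \eqref{eq:indep}, since $\chi(1,1)=0$ implies that $\chi$ annihilates functions independent of $t$. Thus $\chi F_{bw}=0$.

For fixed $y$, the function $t\mapsto F_{bw}(t,y)$ is bounded. We have shown that its distributional Fourier transform is supported on $\{\pm1\}^2$. It is therefore a linear combination of the four characters $(\pm1)^{t_1}(\pm1)^{t_2}$ with polynomial coefficients. Boundedness forces these coefficients to be constant, which proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
If the theorem fails, there are domains $\La_n$ satisfying \eqref{eq:seq} such that $|\Pp_{\La_n}(E)-\mu_s(E)|>\theta$ for all $n$.

By Cramer's rule and the expansion of the determinant,
\[
|K_{\La_n}^{-1}(b,w)|\le G_{\La_n}(w,b).
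\]
By Proposition \ref{pro:growth}, we can pass to a subsequence along which $K_{\La_n}^{-1}$ converges pointwise to a kernel $J$. We may also assume that $\Pp_{\La_n}$ converges locally to a Gibbs measure $\mu$.

The kernel $J$ satisfies the hypotheses of Proposition \ref{pro:periodic}, and $\mu$ is given by \eqref{eq:det} with $J$ in place of $K_\La^{-1}$. Hence $\mu$ is invariant under $(2\Z)^2$.

Theorem \ref{th:local} applies with every $\kappa>0$, and Lemma \ref{lem:conc} passes to the limit. Therefore
\[
|t|^{-1}\big(h(t)-h(0)-s\cdot t\big)\to0\qquad\text{in $\mu$-probability as }|t|\to\infty .
\]
By the ergodic theorem, almost every $(2\Z)^2$-ergodic component of $\mu$ has slope $s$. These components are Gibbs measures, so by Theorem \ref{th:known}(1) they all equal $\mu_s$. Thus $\mu=\mu_s$, which is a contradiction. \qed

\subsection{Proofs of Corollary \ref{cor:shape} and Theorem \ref{th:unique}}
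Fix a local event $E$ and $\theta>0$, and let $\eps$ be given by Theorem \ref{th:main}.

For the corollary, use differentiability to choose a small $a>0$ such that
\[
|\mathfrak h(x)-s\cdot(x-x_0)|\le\eps a/4\qquad\text{on }D(x_0,2a).
\]
The rescaled height differences are uniformly bounded, so their expectations converge uniformly to $\mathfrak h$. For large $n$, the domain $\La_n-t_n$ thus satisfies the hypothesis of Theorem \ref{th:main} with $R=an$. This proves Corollary \ref{cor:shape}.

For Theorem \ref{th:unique}, condition on the dimers that are not contained in the vertex set of $D_{2R_n}$. The conditional law is $\Pp_\La$, for a random domain $\La$ that contains $D_{R_n}$. The random variable in the hypothesis is bounded, so it tends to zero in $L^1$. By Markov's inequality, with probability tending to one this domain satisfies $|u|\le\eps R_n$ on $D_{R_n}$. Averaging Theorem \ref{th:main} over $\La$ and letting $n\to\infty$ gives $|\mu(E)-\mu_s(E)|\le\theta$. Since $E$ and $\theta$ are arbitrary, $\mu=\mu_s$. \qed

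\end{document}
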